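\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\tp}{\tilde{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Bp}{B^{1/2}_{2,\infty}}
\newcommand{\Bm}{B^{-1/2}_{2,\infty}}

\begin{document}
\title{Local and global uniqueness for the Einstein vacuum equations in $C^{1,1/2}$ and in Besov--Morrey spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein vacuum equations in $n+1$ dimensions for metrics whose curvature is only a distribution. We prove that two $C^{1,1/2}$ solutions with the same Cauchy data are isometric near the initial hypersurface, and that they have a common extension if they are globally hyperbolic. The proof combines a causal nonlocal gauge with a logarithmic interpolation inequality. It works in a Besov--Morrey class which also contains the $H^s$ solutions with $s>\frac n2+1$, and so it improves the uniqueness theorems of Planchon--Rodnianski and Chru\'sciel.
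\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem for the Einstein vacuum equations $(n\geq2)$:
\begin{equation}\label{EV}\begin{cases}
\Ric(g)=\Lambda g \quad\text{in } M,\\
\iota^*g=\gamma,\quad \mathrm{II}(\iota)=k\quad\text{on }\Sigma.
\end{cases}\end{equation}
The data are a connected $n$-manifold $\Sigma$, a Riemannian metric $\gamma$ and a symmetric tensor $k$, and $\Lambda$ is a real constant. The unknowns are a time-oriented Lorentzian manifold $(M,g)$ of dimension $d=n+1$ and a spacelike embedding $\iota:\Sigma\to M$. We write $\mathrm{II}(\iota)$ for the second fundamental form with respect to the future unit normal. For a $C^1$ metric, the tensor
\[
\Ric_{\mu\nu}=\p_a\Gamma^a_{\mu\nu}-\p_\mu\Gamma^a_{a\nu}+\Gamma^a_{ab}\Gamma^b_{\mu\nu}-\Gamma^a_{\mu b}\Gamma^b_{a\nu}
\]
is a distribution of order one. By approximation, it transforms covariantly under $C^2$ diffeomorphisms. Thus \eqref{EV} makes sense for $C^1$ metrics, and uniqueness can only hold up to isometry.

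Choquet-Bruhat \cite{CB} proved local existence and uniqueness for regular data, and Choquet-Bruhat and Geroch \cite{CBG} obtained the global uniqueness theorem; see also \cite{Sb}. Hughes, Kato and Marsden \cite{HKM} constructed $H^s$ solutions for $s>\frac n2+1$, but uniqueness up to isometry needed one more derivative. Planchon and Rodnianski removed this loss (see \cite[Section 4.3]{CGP}), and Parlongue \cite{P} extended their argument to matter models. Chru\'sciel \cite{Ch} then proved global uniqueness for integer $s>\frac n2+1$. For $n=3$, rougher solutions were studied in particular gauges in \cite{KR,ST,KRS,LR}.

None of these results gives uniqueness for an arbitrary pair of $C^2$ metrics, that is, for classical solutions of \eqref{EV}, and still less for metrics with distributional curvature. Chru\'sciel \cite{Ch} left open whether his theorem extends to more general classes of data. Our purpose is to prove local and global uniqueness half a derivative below $C^2$, in every dimension and without any gauge condition.

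The main obstacle is the passage to wave coordinates. These are found by solving a wave equation, which does not preserve H\"older regularity, so the metric need not remain Lipschitz. Elliptic gauges preserve H\"older regularity but are not causal. We use instead a gauge defined by averaging along the rays of a cone. It gains one derivative, it is causal, and it still leads to a wave equation for the difference of two solutions.

We now define our class. Fix $0<\delta<\frac12$. For a function $f$ on $\R^d$, set $f^y=f(\cdot+y)-f$ and
\[
\|f\|_E=\sup_{z\in\R^d,\ 0<r\leq1}r^{-\frac{d-1}2-\delta}\|f\|_{L^2(B(z,r))},\qquad
\|f\|_\X=\|f\|_{L^\infty}+\sup_{y\neq0}\frac{\|f^y\|_E}{|y|^{1/2}}.
\]
The space $\X$ is a Besov--Morrey space of the type introduced in \cite{KY}. It grows as $\delta$ decreases, and $C^{1/2}\subset\X\subset C^\delta$. Let $\X^m$ consist of the functions whose derivatives of order at most $m$ lie in $\X$. A solution $(M,g,\iota)$ is \emph{of class $\X$} if $M$ has an atlas with $\X^2_\loc$ transition maps, $g\in\X^1_\loc$ and $\iota\in C^{2,\delta}_\loc$. It is \emph{globally hyperbolic} if $M$ is connected and every inextendible causal curve meets $\iota(\Sigma)$ exactly once. All isometries between solutions are understood to be $C^2$ and to preserve the time orientation.

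We prove the following theorem.

\begin{theo}\label{main}
Let $n\geq2$, and let $(M_i,g_i,\iota_i)$, $i=1,2$, be solutions of \eqref{EV} of class $\X$ with the same data $(\Sigma,\gamma,k)$.

(a) Local uniqueness: There is an isometry $\Phi$ from a neighborhood of $\iota_1(\Sigma)$ onto a neighborhood of $\iota_2(\Sigma)$ such that $\Phi\circ\iota_1=\iota_2$. Its germ along $\iota_1(\Sigma)$ is unique.

(b) Global uniqueness: If both solutions are globally hyperbolic, there are a globally hyperbolic solution $(M,g,\iota)$ of class $\X$ and isometric embeddings $\Phi_i:M_i\to M$ such that $\Phi_i\circ\iota_i=\iota$.

In particular, (a) and (b) hold for $C^{1,1/2}_\loc$ metrics.
\end{theo}

\begin{rema}
For $H^s$ solutions in the sense of \cite{Ch} with $s>\frac n2+1$, the second derivatives of $g$ lie locally in $L^\infty_tL^m_x$ for some $m>n$. By Lemma \ref{space}(c) below, these solutions are of class $\X$ for small $\delta$. The manifold in (b) is the union of the images of $M_1$ and $M_2$, so it has any local regularity which they share. Hence Theorem \ref{main} contains the uniqueness results of \cite{CGP,Ch}, for every real $s>\frac n2+1$.
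\end{rema}

\begin{rema}
The curvature of a solution of class $\X$ need not be a measure. Indeed, the plane wave
\[
g=-2\,du\,dv+\ell(u)^2\big(e^{2b(u)}dy_1^2+e^{-2b(u)}dy_2^2\big),\qquad \ell''+(b')^2\ell=0,\quad \ell>0,
\]
is Ricci flat for every $b\in C^{1,1/2}$, and its curvature involves $b''$. If $b'$ has unbounded variation on every interval, then $g$ is nowhere in $H^2$. Theorem \ref{main} shows that such a wave is determined by its Cauchy data, with no symmetry assumed of the competing solution.
\end{rema}

\begin{rema}
We make no existence claim for general data of this regularity, and we do not know whether the exponent $\frac12$ is optimal. Our class does not contain all the solutions of \cite{KR,ST,KRS,LR}, since these need not be $C^1$.
\end{rema}

Several tools come from earlier work. Cone-supported inverses of the divergence were introduced by Oh and Tataru \cite{OT}. They were developed for the constraint equations and the Killing operator in \cite{MT,IMOT}, following ideas of Bogovski\u{\i} and Reshetnyak. Averaged line integrals also appear in linearized gravity \cite{DG}. Estimating a difference one derivative lower, in a Besov space with third index $\infty$, and closing the estimate by logarithmic interpolation, is a technique from fluid mechanics; see Danchin \cite{Da} and Li, Tan and Yin \cite{LTY}. The passage from (a) to (b) follows the scheme of \cite{CBG,Sb,Ch}.

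Section 2 contains the properties of $\X$, the conic operators and the linear estimates. Theorem \ref{main} is proved in Section 3.

\bigskip
\noindent\textbf{Notations.} We write $z=(t,x)\in\R^d$, $z^0=t$, $B_r=B(0,r)$ and $\eta=\mathrm{diag}(-1,1,\dots,1)$. Repeated indices are summed, $\p$ is the space-time gradient, and $\tp_a=e^{-t}\p_ae^t=\p_a+\delta^0_a$. The class $S^m$ consists of the symbols with $|\p_\xi^\beta\sigma(\xi)|\leq C_\beta(1+|\xi|)^{m-|\beta|}$. In estimates on $\R^d$, the constants $C$ and those hidden in $\lesssim$ do not depend on the metrics, while $C_*$ may depend on them.

\section{Littlewood--Paley analysis and linear estimates}

Let $\Delta_j$, $j\geq-1$, be the nonhomogeneous dyadic blocks on $\R^d$, and let $S_j=\sum_{l<j}\Delta_l$. Note that they act on time as well as on space. The Besov norms are
\[
\|u\|_{B^s_{2,r}}=\big\|(2^{js}\|\Delta_ju\|_{L^2})_j\big\|_{\ell^r}.
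\]
We use their standard properties (see \cite{BCD}). In particular, the norm of $\Bp$ is equivalent to $\|u\|_{L^2}+\sup_y|y|^{-1/2}\|u^y\|_{L^2}$, and $\Bm$ is a real interpolation space between $H^{-1}$ and $L^2$. Splitting the sum at $j=N$ gives the logarithmic interpolation inequality in the form
\begin{equation}\label{log}
\|u\|_{B^{1/2}_{2,1}}\lesssim N\|u\|_{\Bp}+2^{-N/2}\|u\|_{H^1},\qquad N\geq1.
\end{equation}

We begin with the properties of $\X$.

\begin{lemm}\label{space}
(a) We have $\|f\|_\X\approx\sup_j2^{j/2}\|\Delta_jf\|_E$ and $C^{1/2}\subset\X\subset C^\delta$. Fourier multipliers with symbol in $S^{-1}$ map $\X^1$ boundedly into $\X^2$.

(b) The space $\X$ is an algebra. It is stable under composition with smooth functions on the left and with bi-Lipschitz homeomorphisms on the right. Moreover, $\|f(\lambda\cdot)\|_\X\leq\|f\|_\X$ for $0<\lambda\leq1$.

(c) If $f$ is bounded and $\int_{B(z,r)}|\p f|\leq C_*r^{d-1+\delta}$ for all $z$ and $r\leq1$, then $f\in\X$.

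(d) If $f\in\X$ vanishes on $\{t=0\}$, then $\mathbf 1_{t>0}f\in\X$.
\end{lemm}

\begin{proof}
(a) We have $\|f\|_E\lesssim\|f\|_{L^\infty}$, so $C^{1/2}\subset\X$. Since $E$ is translation invariant, convolution with an $L^1$ kernel is bounded on $E$. For $j\geq0$ the kernel of $\Delta_j$ has mean zero, so $\Delta_jf$ is an average of the differences $f^y$ at scale $2^{-j}$. This gives $\|\Delta_jf\|_E\lesssim2^{-j/2}\|f\|_\X$. Conversely,
\[
\|(\Delta_jf)^y\|_E\lesssim\min(1,2^j|y|)\|\Delta_jf\|_E,\qquad
\|\Delta_jf\|_{L^\infty}\lesssim2^{j(\frac12-\delta)}\|\Delta_jf\|_E.
\]
The second bound follows from the Cauchy--Schwarz inequality on a tiling by cubes of side $2^{-j}$. Summing in $j$ gives the equivalence of norms and $\X\subset C^\delta$. If $\sigma\in S^0$, the kernels of $\sigma(D)\Delta_j$ are bounded in $L^1$, so $\sigma(D)$ is bounded on $\X$. The last claim follows.

(b) Products and left compositions are estimated pointwise. A change of variables shows that the dilation multiplies the second term of the norm by at most $\lambda^\delta$. A bi-Lipschitz map $\varphi$ acts boundedly on $E$. For $|y|\approx2^{-j}\leq1$, part (a) then gives
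\[
\|(f\circ\varphi)^y\|_E\leq C_\varphi\big(\|f-S_jf\|_E+|y|\,\|\p S_jf\|_E\big)\leq C_\varphi|y|^{1/2}\|f\|_\X.
\]
For $|y|\geq1$ the $L^\infty$ bound suffices.

(c), (d) We must show that $\int_{B(z,r)}|f^y|^2\leq C_*|y|r^{d-1+2\delta}$ for $r\leq1$. For a function in $C^\delta$ this is automatic when $|y|\geq r$, so let $|y|\leq r$. In (c), Morrey's lemma gives $f\in C^\delta$, and
\[
\int_{B(z,r)}|f^y|^2\leq C_*|y|^\delta\,|y|\int_{B(z,2r)}|\p f|\leq C_*|y|r^{d-1+2\delta}.
\]
In (d), the function $\mathbf 1_{t>0}f$ is in $C^\delta$. The strip $\{|t|\leq|y|\}$ contributes at most $C_*|y|^{2\delta}|y|r^{d-1}$, and the rest of the ball is controlled by $\|f\|_\X$.
\end{proof}

It follows that $\X^2_\loc$ diffeomorphisms preserve $\X^1_\loc$ tensors and are stable under composition and inversion. An isometry $\psi$ from $g$ to $g'$ satisfies
\begin{equation}\label{iso}
\p_a\p_b\psi^c=\Gamma^e_{ab}\,\p_e\psi^c-\Gamma'^{\,c}_{ef}(\psi)\,\p_a\psi^e\p_b\psi^f.
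\end{equation}
Hence it belongs to $\X^2_\loc$ when $g,g'\in\X^1_\loc$.

Next we give the product and commutator estimates.

\begin{lemm}\label{prod}
For $a\in\X$ and $u,w\in L^2$,
\[
\|au\|_{\Bp}\lesssim\|a\|_\X\|u\|_{\Bp},\qquad \|aw\|_{\Bm}\lesssim\|a\|_\X\|w\|_{B^{-1/2}_{2,1}}.
\]
\end{lemm}

\begin{proof}
Tile $\R^d$ by cubes $Q$ of side $2^{-j}$. Then $\sum_Q\sup_Q|\Delta_ju|^2\lesssim2^{jd}\|\Delta_ju\|_{L^2}^2$ and $\int_Q|b|^2\lesssim2^{-j(d-1+2\delta)}\|b\|_E^2$. Therefore
\[
\|bu\|_{L^2}\lesssim\|b\|_E\sum_j2^{j(\frac12-\delta)}\|\Delta_ju\|_{L^2}\lesssim\|b\|_E\|u\|_{\Bp}.
\]
The first estimate follows from $(au)^y=a(\cdot+y)u^y+a^yu$. The second follows from the first by duality.
\end{proof}

\begin{lemm}\label{comm}
For $b\in W^{1,\infty}$, $\sigma\in S^0$ and $w\in L^2$,
\[
\|[b,\sigma(D)]w\|_{\Bp}+\sup_j2^{-j/2}\|[b,\Delta_j]w\|_{H^1}\leq C_\sigma\|b\|_{W^{1,\infty}}\|w\|_{\Bm}.
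\]
\end{lemm}

\begin{proof}
Let $\|b\|_{W^{1,\infty}}=1$, and let $\|\cdot\|$ be the operator norm on $L^2$. We use two facts. If $A$ is the convolution with $\kappa$, then $\|[b,A]\|\leq\int|y||\kappa(y)|dy$. If $|j-l|\geq4$, then $\|\Delta_jb\Delta_l\|\lesssim2^{-\max(j,l)}$, because only frequencies of $b$ of size at least $c2^{\max(j,l)}$ contribute.

These facts give $\|\Delta_j[b,\sigma(D)]\Delta_l\|\lesssim2^{-\max(j,l)}$ for all $j,l$. Indeed, when $|j-l|\leq3$ we may replace $\sigma(D)$ by $\sigma(D)\sum_{|i-l|\leq5}\Delta_i$ and use the first fact, and otherwise we use the second. The first estimate follows, since $\sum_l2^{(j+l)/2-\max(j,l)}\lesssim1$.

Since $\p[b,\Delta_j]=(\p b)\Delta_j+[b,\p\Delta_j]$, the operators $[b,\Delta_j]$ are uniformly bounded from $L^2$ to $H^1$. For $l\geq j+4$, the operator $[b,\Delta_j]\Delta_l=-\Delta_jb\Delta_l$ has norm $O(2^{j-l})$ from $L^2$ to $H^1$. The second estimate follows, since $\sum_l\min(1,2^{j-l})2^{l/2}\lesssim2^{j/2}$.
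\end{proof}

We now introduce the operators which define the gauge. Let $\mathcal C=\{t\geq|x|\}$, and fix $\theta\in C_c^\infty$ supported in the interior of $\mathcal C$, with $\int\theta=1$. As in \cite{OT,MT}, set
\[
K^af(z)=\int_0^\infty\!\!\int v^a\theta(v)f(z-sv)\,dv\,ds.
\]
This is a convolution with a locally integrable kernel supported in $\mathcal C$. It acts on distributions supported in the sum of $\mathcal C$ and a compact set. For a covector $Y$ and a symmetric tensor $S$, define
\[
(\D Y)_{ab}=\p_aY_b+\p_bY_a,\qquad (\K S)_b=K^aS_{ab}-\tfrac12\p_bK^aK^cS_{ac},\qquad \Pi=I-\D\K.
\]

\begin{lemm}\label{cone}
(a) We have $\K\D=I$ and $\Pi\D=0$.

(b) The supports of $\K S$ and $\Pi S$ lie in $\operatorname{supp}S+\mathcal C$. The operator $\Pi$ commutes with derivatives and with dilations.

(c) The operator $e^{-t}\K e^t$ is a Fourier multiplier with symbol in $S^{-1}$, and $e^{-t}\Pi e^t=\pi(D)$ with $\pi\in S^0$.
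\end{lemm}

\begin{proof}
Since $v^a(\p_af)(z-sv)=-\frac{d}{ds}f(z-sv)$, we have $\p_aK^a=I$. For $S=\D Y$ it follows that
\[
K^aS_{ab}=Y_b+\p_bK^aY_a,\qquad K^aK^cS_{ac}=2K^aY_a.
\]
This proves (a). Part (b) holds because the kernel of $K^a$ is supported in $\mathcal C$ and homogeneous of degree $1-d$. Finally, the symbol of $e^{-t}K^ae^t$ is
\[
\int_0^\infty\Theta^a(s\xi,s)\,ds,\qquad\text{where}\quad\Theta^a(\xi,s)=\int v^a\theta(v)e^{-iv\cdot\xi-sv^0}dv.
\]
For $s\geq0$, the function $\Theta^a$ and its $\xi$-derivatives decay rapidly in $|\xi|+s$. So this symbol is in $S^{-1}$, and (c) follows.
\end{proof}

We close the section with two results based on exponential weights. The first concerns the wave operator.

\begin{lemm}\label{wave}
There is $\varepsilon_0>0$ with the following property. Let $g^{ab}$ be symmetric with $\|g^{ab}-\eta^{ab}\|_{W^{1,\infty}}\leq\varepsilon_0$, and let $Pu=\tp_a(g^{ab}\tp_bu)$. Then
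\[
\|u\|_{\Bp}\lesssim\|Pu\|_{\Bm}\qquad\text{for all }u\in H^1.
\]
\end{lemm}

\begin{proof}
For real $f\in C_c^\infty$, integration by parts gives
\[
\int e^{-2t}\p_a(g^{ab}\p_bf)\p_tf=\int e^{-2t}\Big(2g^{0b}\p_bf\p_tf-g^{ab}\p_af\p_bf+\tfrac12\p_tg^{ab}\p_af\p_bf\Big).
\]
The bracket equals $-(1+O(\varepsilon_0))|\p f|^2$. With $v=e^{-t}f$, we have $\|e^{-t}\p f\|_{L^2}^2=\|\p v\|_{L^2}^2+\|v\|_{L^2}^2$. Hence $\|v\|_{H^1}\lesssim\|Pv\|_{L^2}$, and this extends to $v\in H^2$ by density. We apply it to $v=\Delta_ju$, which satisfies
\[
P\Delta_ju=\Delta_jPu+\tp_a[g^{ab}-\eta^{ab},\Delta_j]\tp_bu.
\]
By Lemma \ref{comm}, $2^{j/2}\|\Delta_ju\|_{L^2}\lesssim\|Pu\|_{\Bm}+\varepsilon_0\|u\|_{\Bp}$. Take the supremum over $j$ and absorb the last term.
\end{proof}

The second result replaces the usual argument with geodesics, which need not be unique for our metrics.

\begin{lemm}\label{rigid}
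Let $\Phi,\Phi'$ be $C^2$ isometric immersions of a connected $C^1$ Lorentzian manifold into another one of the same dimension. If they agree, together with their differentials, on a nonempty $C^2$ hypersurface $S$, then $\Phi=\Phi'$.
\end{lemm}

\begin{proof}
Near a point of $S$, let $\psi=\Phi'^{-1}\circ\Phi$. Choose a $C^2$ chart centered at that point in which $S=\{t=|x|^2\}$, with a prescribed side of $S$ given by $t>|x|^2$. The covector
\[
Y_a=\mathbf 1_{t>|x|^2}\,g_{ab}(0)(\psi^b-z^b)
\]
is $C^1$. Since $\psi^*g=g$, it satisfies $|\D Y|\leq C_*|Y|+\frac12|\p Y|$ near $0$. Let $Z=\chi(t)Y$, where $\chi=1$ for $t\leq T$ and $\chi=0$ for $t\geq2T$. For small $T$, the field $Z$ is compactly supported in that neighborhood of $0$.

For $\zeta,v\in\mathbb C^d$ we have $|\zeta\otimes v+v\otimes\zeta|^2\geq2|\zeta|^2|v|^2$. We use this with $\zeta=i\xi+\tau e_0$. Plancherel's theorem then gives, for $\tau>0$,
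\begin{align*}
\tau\|e^{-\tau t}Z\|_{L^2}\leq\|e^{-\tau t}\p Z\|_{L^2}&\leq\|e^{-\tau t}\D Z\|_{L^2}\\
&\leq\big(C_*\tau^{-1}+\tfrac12\big)\|e^{-\tau t}\p Z\|_{L^2}+C_*e^{-\tau T}.
\end{align*}
Letting $\tau\to\infty$, we get $Z=0$ for $t<T$. The same argument applies on the other side, so $\Phi=\Phi'$ near $S$.

Let $O$ be the interior of $\{\Phi=\Phi'\}$. If $\p O\neq\emptyset$, some coordinate ball contained in $O$ touches $\p O$. The first part of the proof, applied to the boundary of that ball, gives a contradiction.
\end{proof}

For maps preserving the time orientation and a spacelike $S$, equality on $S$ already implies equality of the differentials on $S$.

\section{Local and global uniqueness in Besov--Morrey spaces}

The proof of Theorem \ref{main} has seven steps. Its core is the following claim, which is established in Steps 2--5.

\medskip
\noindent$(H)$\quad\emph{Let $g,\tilde g$ be vacuum metrics of class $\X^1$ near $0\in\R^d$, with $g(0)=\eta$ and $g=\tilde g$ for $t\leq0$. Then there is a $C^2$ diffeomorphism $\varphi$ near $0$ such that $\varphi=\id$ for $t\leq0$ and $\varphi^*\tilde g=g$.}

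\bigskip
\noindent\textbf{Step 1: Reduction to two metrics with the same past.}
Fix a point of $\Sigma$ and coordinates $x$ centered there, with $\gamma_{jl}(0)=\delta_{jl}$. Consider one of the two solutions in a chart, and let $\nu$ be the future unit normal. Put
\[
f_0=\iota,\qquad f_1=\nu,\qquad f_2=-\Gamma(\nu,\nu),
\]
so that $f_l\in C^{2-l,\delta}$. Choose $\rho\in C_c^\infty(\R^n)$ with integral one and vanishing moments of orders one and two. Near $0$, define
\[
\Psi(t,x)=\sum_{l=0}^2\frac{t^l}{l!}\int\rho(y)f_l(x-ty)\,dy.
\]
Let $P_l$ be the Taylor polynomial of $f_l$ of degree $2-l$ at $x_0$. The derivatives of order $m$ of $\Psi-\sum_lt^lP_l(x)/l!$ at $(t,x_0)$ are $O(|t|^{2+\delta-m})$. Hence $\Psi$ is $C^2$, it satisfies $\p_t^l\Psi(0,\cdot)=f_l$, and $|\p^3\Psi|\leq C_*|t|^{\delta-1}$. By Lemma \ref{space}(c), $\Psi$ is an $\X^2$ diffeomorphism near $0$.

In the coordinates given by $\Psi$, we have $\p_t=\nu$ and $\nabla_{\p_t}\p_t=0$ on $\{t=0\}$. So the metric $G=\Psi^*g$ satisfies, at $t=0$,
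\[
G_{00}=-1,\quad G_{0j}=0,\quad G_{jl}=\gamma_{jl},\qquad \p_tG_{00}=\p_tG_{0j}=0,\quad\p_tG_{jl}=2k_{jl}.
\]
Thus the two metrics $G_i=\Psi_i^*g_i$ agree to first order on $\{t=0\}$, and $G_i(0)=\eta$.

By Lemma \ref{space}(d), the metric $G^+=G_1+\mathbf 1_{t>0}(G_2-G_1)$ is of class $\X^1$ near $0$. It is vacuum on each side of $\{t=0\}$. Its Christoffel symbols are continuous, so there is no surface term, and it is vacuum near $0$. Assuming $(H)$, we get $\varphi_+$ with $\varphi_+^*G^+=G_1$ and $\varphi_+=\id$ for $t\leq0$. This map preserves $\{t>0\}$, so $\varphi_+^*G_2=G_1$ there. Reversing time, we get $\varphi_-$ with $\varphi_-=\id$ for $t\geq0$ and $\varphi_-^*G_2=G_1$ for $t<0$. Therefore
\begin{equation}\label{locPhi}
\Psi_2\circ(\varphi_++\varphi_--\id)\circ\Psi_1^{-1}
\end{equation}
is an isometry, defined near the chosen point, which carries $\iota_1$ to $\iota_2$.

\bigskip
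\noindent\textbf{Step 2: Localization.}
We turn to $(H)$. As in Holmgren's theorem, we take $t+|x|^2$ as a new time coordinate. Then $g=\tilde g$ for $t\leq|x|^2$, and still $g(0)=\eta$. Let $\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. For small $\lambda\in(0,\frac18]$, replace $g$ by $\eta+\zeta\,(g(\lambda\cdot)-\eta)$, and do the same with $\tilde g$.

The new metrics are defined on $\R^d$ and are vacuum in $B_1$, with a rescaled constant which we still call $\Lambda$. By Lemma \ref{space}(b), their distance to $\eta$ in $\X^1$ is at most $C_*\lambda$. We may therefore fix $\lambda$ so that
\begin{equation}\label{small}
\|g-\eta\|_{\X^1}+\|\tilde g-\eta\|_{\X^1}\leq\varepsilon,
\end{equation}
where $\varepsilon$ is a small constant independent of the metrics. Moreover,
\[
\operatorname{supp}(\tilde g-g)\subset\Omega:=\{\lambda|x|^2\leq t\leq2,\ |x|\leq t+2\}\subset B_5.
\]
Since $|x|\leq4$ on $\Omega$ and $8\lambda\leq1$, we have
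\begin{equation}\label{Omega}
(\Omega+\mathcal C)\cap\{t\leq2\}\subset\Omega.
\end{equation}

\bigskip
\noindent\textbf{Step 3: The conic gauge.}
We look for $\varphi=\id+X$, with $X$ supported in $\Omega$, such that
\begin{equation}\label{gauge}
h:=\varphi^*\tilde g-g\qquad\text{satisfies}\qquad\K h=0\quad\text{for }t<1.
\end{equation}
We identify $X$ with the covector $X_b=\eta_{bc}X^c$. With $q=\tilde g-\eta$, we have $h=\D X+N(X)$, where
\[
N(X)_{ab}=q_{ce}(\varphi)\,\p_a\varphi^c\p_b\varphi^e-(g-\eta)_{ab}+\eta_{ce}\,\p_aX^c\p_bX^e.
\]
Let $\mathcal B_r$ be the set of $X$ supported in $\Omega$ with $\|X\|_{\X^2}\leq r$. For small $r$ and $X\in\mathcal B_r$, the map $\varphi$ is a diffeomorphism of $\R^d$ with uniform bi-Lipschitz bounds, and $N(X)$ is supported in $\Omega$. Lemma \ref{space} and \eqref{small} give, for $X,Y\in\mathcal B_r$,
\[
\|N(X)\|_{\X^1}\lesssim\varepsilon+r^2,\qquad\|N(X)-N(Y)\|_{L^2}\lesssim(\varepsilon+r)\|X-Y\|_{H^1}.
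\]
The second bound uses only the $W^{1,\infty}$ norm of $q$.

Let $\chi(t)$ be smooth, with $\chi=1$ for $t\leq1$ and $\chi=0$ for $t\geq2$. Define
\[
\mathcal T X=-\chi\,\K N(X).
\]
By Lemma \ref{cone}(b) and \eqref{Omega}, $\mathcal TX$ is supported in $\Omega$. By Lemmas \ref{cone}(c) and \ref{space}(a), the operator $\chi\K$ is bounded from $\X^1$ to $\X^2$ and from $L^2$ to $H^1$ on tensors supported in $\Omega$. The bounds do not depend on $\lambda$, because $\Omega\subset B_5$.

Take $r=C_0\varepsilon$, with $C_0$ large and then $\varepsilon$ small. Then $\mathcal T$ maps $\mathcal B_r$ into itself and is a contraction for the $H^1$ norm. The set $\mathcal B_r$ is closed in $H^1$, by Ascoli's theorem and Fatou's lemma. So $\mathcal T$ has a fixed point $X$. Since $\K\D=I$, we get $\K h=X+\K N(X)=0$ for $t<1$. This proves \eqref{gauge}. Note that $h\in\X^1$ is supported in $\Omega$ and that $\|h\|_{\X^1}\lesssim\varepsilon$.

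\bigskip
\noindent\textbf{Step 4: A wave equation for the difference.}
Every $C^1$ metric satisfies
\begin{equation}\label{ric}
2\Ric(g)=-\p_a(g^{ab}\p_bg)+\D V(g)+Q(g)(\p g,\p g),
\end{equation}
where $V(g)_\nu=g^{ab}\p_ag_{b\nu}-\p_\nu\log\sqrt{|\det g|}$ and $Q(g)$ is bilinear and smooth in $g$. For smooth metrics this follows from $\Gamma^a_{a\nu}=\p_\nu\log\sqrt{|\det g|}$ and the identity
\[
\p_a(g^{ab}\p_\mu g_{b\nu})=\p_\mu(g^{ab}\p_ag_{b\nu})+\p_ag^{ab}\p_\mu g_{b\nu}-\p_\mu g^{ab}\p_ag_{b\nu}.
\]
The general case follows by approximation.

Set $G=\varphi^*\tilde g=g+h$ and $T=\lambda/16$. Then $\Omega\cap\{t\leq T\}\subset B_{1/2}$ and $\varphi(B_{1/2})\subset B_1$. Both $g$ and $G$ are vacuum in $B_{1/2}$, and they coincide outside $\Omega$. Hence $\Ric(G)-\Ric(g)=\Lambda h$ on the whole half-space $\{t<T\}$. With $Lh=\p_a(g^{ab}\p_bh)$, formula \eqref{ric} gives
\begin{equation}\label{diff}
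Lh=\D\big(V(G)-V(g)\big)+F\qquad\text{for }t<T,
\end{equation}
where
\[
F=-\p_a\big((G^{ab}-g^{ab})\p_bG\big)+Q(G)(\p G,\p G)-Q(g)(\p g,\p g)-2\Lambda h.
\]
By Lemma \ref{space}(b), we can write
\[
F=\p_a(\alpha^ah)+\beta^a\p_ah+\omega h
\]
with matrix coefficients $\alpha^a,\beta^a,\omega\in\X$. All the terms in \eqref{diff} are supported in $\Omega$.

We apply $\Pi$ to \eqref{diff}. Since $\Pi\D=0$ and $\Pi$ is causal by Lemma \ref{cone}(b), we get $\Pi Lh=\Pi F$ for $t<T$. The gauge condition \eqref{gauge} gives $\Pi h=h$ for $t<T$. Also $L\Pi h-\Pi Lh=\p_a[g^{ab},\Pi]\p_bh$. Consequently the distribution $R$ defined on $\R^d$ by
\begin{equation}\label{weq}
Lh=\Pi F+\p_a[g^{ab},\Pi]\p_bh+R
\end{equation}
is supported in $\{t\geq T\}$.

Compactly supported elements of $\X$ belong to $\Bp$. Hence $e^{-t}Lh$ and $e^{-t}F$ lie in $\Bm$. By Lemmas \ref{comm} and \ref{cone}(c), it follows that $e^{-t}R\in\Bm$.

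\bigskip
\noindent\textbf{Step 5: Vanishing of the difference.}
For $\tau\geq2$, write $f_\tau(z)=f(z/\tau)$ and set $u=e^{-t}h_\tau$. We rescale \eqref{weq} and multiply it by $e^{-t}$. Since $\Pi$ commutes with dilations, we obtain
\begin{align*}
\tp_a(g_\tau^{ab}\tp_bu)&=\tau^{-1}\pi(D)\Big(\tp_a(\alpha^a_\tau u)+\beta^a_\tau\tp_au+\tau^{-1}\omega_\tau u\Big)\\
&\quad+\tp_a[g^{ab}_\tau-\eta^{ab},\pi(D)]\tp_bu+\tau^{-2}(e^{-\tau t}R)_\tau.
\end{align*}
The coefficients $\alpha_\tau,\beta_\tau,\omega_\tau$ are bounded in $\X$ uniformly in $\tau$, and $\|g_\tau^{ab}-\eta^{ab}\|_{W^{1,\infty}}\lesssim\varepsilon$. Lemmas \ref{prod}, \ref{comm} and \ref{wave} therefore yield
\begin{equation}\label{est}
\|u\|_{\Bp}\leq C\varepsilon\|u\|_{\Bp}+\frac{C_*}{\tau}\|u\|_{B^{1/2}_{2,1}}+\frac{C}{\tau^2}\|(e^{-\tau t}R)_\tau\|_{\Bm}.
\end{equation}
We take $\varepsilon$ so small that $C\varepsilon\leq\frac12$. Only the term $\beta^a_\tau\tp_au$ requires the stronger norm $B^{1/2}_{2,1}$.

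To bound the last term, write $e^{-\tau t}R=m(t)e^{-t}R$. Here $m$ is $e^{-(\tau-1)t}$ times a fixed cutoff, which equals $0$ for $t\leq T/2$ and $1$ for $t\geq3T/4$. Multiplication by $m$ has norm at most $C_*\tau e^{-\tau T/2}$ on $L^2$ and on $H^{-1}$. The dilation $f\mapsto f_\tau$ has norm at most $\tau^{d/2+1}$ on both spaces. By interpolation, the last term of \eqref{est} is at most $C_*\tau^{d/2}e^{-\tau T/2}$.

Since $h$ is supported in $\{t\geq0\}$, we also have $\|u\|_{H^1}\leq C_*\tau^{d/2}$. Inserting \eqref{log} into \eqref{est}, we find
\[
\|u\|_{\Bp}\leq\frac{C_*N}{\tau}\|u\|_{\Bp}+C_*\tau^{d/2}\big(2^{-N/2}+e^{-\tau T/2}\big),
\]
with $C_*$ independent of $N$ and $\tau$. Choose $N=\lfloor c\tau\rfloor$, where $c=1/(2C_*)$ and $\tau$ is large. The first term on the right is then absorbed. Since $\tau^{d/2}\|e^{-\tau t}h\|_{L^2}=\|u\|_{L^2}\lesssim\|u\|_{\Bp}$, we conclude that
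\[
\|e^{-\tau t}h\|_{L^2}\leq C_*e^{-\tau t_0},\qquad t_0=\tfrac12\min(c\log2,\,T)>0.
\]
Letting $\tau\to\infty$ gives $h=0$ for $t<t_0$. So $\varphi^*\tilde g=g$ near the origin. Moreover $\varphi=\id$ on $\{t\leq\lambda|x|^2\}$, which is the set $\{t\leq0\}$ in the original coordinates. This proves $(H)$.

\bigskip
\noindent\textbf{Step 6: Local uniqueness.}
From now on we identify $\Sigma$ with its images. After shrinking $M_1$, we may assume that $\Sigma$ is closed in it. By \eqref{locPhi}, $\Sigma$ is covered by open sets $V_\alpha$ which carry isometries $\Phi_\alpha$ into $M_2$ equal to the identity on $\Sigma$. By Lemma \ref{rigid}, any two such maps agree near each point of $\Sigma$ where both are defined. This also gives the uniqueness of the germ.

Refining the cover, choose a locally finite family of open sets $W_\alpha$ which covers $\Sigma$ and satisfies $\overline W_\alpha\subset V_\alpha$. Consider the points $z\in\bigcup W_\alpha$ such that $\Phi_\alpha(z)=\Phi_\beta(z)$ whenever $z\in\overline W_\alpha\cap\overline W_\beta$. They form a neighborhood of $\Sigma$, and on its interior the maps $\Phi_\alpha$ define an isometric immersion $\Phi$. A local diffeomorphism which restricts to an embedding of a submanifold is injective on some neighborhood of that submanifold. This proves (a).

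\bigskip
\noindent\textbf{Step 7: Global uniqueness.}
We use the following facts about a $C^1$ spacetime with a spacelike Cauchy hypersurface $\Sigma$; see \cite{CG,Sa,Mi}, and also \cite{BS} for (C3). They apply here because every $C^2$ manifold has a compatible smooth atlas.
\begin{itemize}
\item[(C1)] The sets $I^\pm(p)$ are open, and $I^-(q)\subset I^-(p)$ if $q\in J^-(p)$. The complement of $\Sigma$ is the disjoint union of $I^+(\Sigma)$ and $I^-(\Sigma)$.
\item[(C2)] The causal relation is closed. For compact $A$, the sets $J^\mp(A)\cap J^\pm(\Sigma)$ are compact. A causal curve contained in a compact set has finite length for any Riemannian metric.
\item[(C3)] If $z\notin J^-(p)$, there is a $C^2$ temporal function $f$ with $f(z)>f(p)$. Here temporal means that $f$ has timelike gradient and increases towards the future.
\end{itemize}

\emph{The largest common part.} For $z\in M_1$, let $P(z)$ be the union of the causal curves between $z$ and $\Sigma$. It is compact. Call an open set $U\supset\Sigma$ \emph{saturated} if $P(z)\subset U$ for all $z\in U$. Saturated sets are connected and are stable under unions and finite intersections. By (C2), if $W\supset\Sigma$ is open, then $\{z:P(z)\subset W\}$ is open and saturated.

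By (a), some saturated set carries an isometric immersion into $M_2$ which is the identity on $\Sigma$. By Lemma \ref{rigid}, any two such immersions agree where both are defined. So there is a largest one, $\psi:U\to M_2$. It maps $U\cap I^\pm(\Sigma)$ into $I^\pm(\Sigma)$.

The map $\psi$ is injective. Indeed, suppose that $\psi(z)=\psi(z')$, with $z,z'\in I^+(\Sigma)$ for instance. Take a past-directed timelike curve from this point to $\Sigma$, and lift it through $\psi$ starting from $z$ and from $z'$. The lifts stay in the compact subsets $P(z)$ and $P(z')$ of $U$, so they exist up to the endpoint. They end at the same point of $\Sigma$, and hence they coincide.

We claim that the graph of $\psi$ is closed in $M_1\times M_2$. Otherwise there are $z_m\in U$ with $z_m\to p_0\notin U$ and $\psi(z_m)\to p_0'$. We may assume that $p_0\in I^+(\Sigma)$. Let $p$ minimize a temporal function on the compact set $P(p_0)\setminus U$. Then
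\begin{equation}\label{min}
P(p)\setminus U=\{p\}.
\end{equation}

\emph{Bounds for $\psi$ near $p$.} Take a small chart in $I^+(\Sigma)$ centered at $p$, with $g_1(p)=\eta$ and $e_0$ future directed. For small $s>0$, the point $-se_0$ lies in $U$ by \eqref{min}. By (C1), it lies in $I^-(z_m)$ for large $m$. Since $U$ is saturated, (C2) gives $\psi(-se_0)\in J^-(p_0')\cap J^+(\Sigma)$. So the timelike curve $\psi(-se_0)$ has finite length, and it has a limit $p'$ as $s\to0$. Fix a chart at $p'$. Along this curve, \eqref{iso} is a linear differential equation for $A=\p\psi$ with integrable coefficients. Hence $A(-se_0)$ stays bounded as $s\to0$.

If $z\in U$ is close to $p$, the segment from $-10|z|e_0$ to $z$ is timelike, so it lies in $U$. Along it, \eqref{iso} gives $|\p A|\leq C_*(|A|+|A|^2)$ as long as $\psi$ stays close to $p'$. By continuity, there is a ball $B$ centered at $p$ such that, on $U\cap B$, the map $\psi$ stays close to $p'$ and $A$, $\p A$ are bounded.

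Any two points $z,w\in U$ close to $p$ are joined in $U$ by the two timelike segments issuing from
\begin{equation}\label{path}
z-10|z-w|e_0.
\end{equation}
Their total length is at most $21|z-w|$. After shrinking $B$, it follows that $\psi$ and $\p\psi$ are Lipschitz on $U\cap B$. By \eqref{iso}, $\p^2\psi$ is $C^\delta$ there.

\emph{Extension of $\psi$.} The compact set $\p B\setminus U$ is disjoint from $J^-(p)$ by \eqref{min}. By (C3), there are finitely many temporal functions $f_i$ with $\max_i(f_i-f_i(p))>0$ on it. For large $\mu$, the temporal function
\[
f=\sum_ie^{\mu(f_i-f_i(p))}
\]
exceeds $f(p)$ on $\p B\setminus U$. So its minimum over $\overline B\setminus U$ is attained at a point $q$ in the interior of $B$. Every past-directed causal curve from $q$ enters $U$ immediately. Since $U$ is saturated, $P(q)\setminus U=\{q\}$.

For large $C_*$, consider the sphere
\[
S=\{z:df(q)(z-q)+C_*|z-q|^2=0\}.
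\]
Near $q$ it is spacelike. By Taylor's formula, $f<f(q)$ on $S\setminus\{q\}$ near $q$, so these points lie in $U$. By the bounds above, $\psi|_S$ extends to a $C^{2,\delta}$ map near $q$. Its induced metric and second fundamental form are those of $S$ away from $q$, and hence also at $q$ by continuity. In particular it is a spacelike embedding near $q$.

We apply (a) to this piece of $S$. We obtain an isometry $\Phi$ from a ball $B(q,r)$ into $M_2$ which equals $\psi$ on $S$. By \eqref{path}, the set $U\cap B(q,r/30)$ lies in a single component of $U\cap B(q,r)$, and this component meets $S\setminus\{q\}$. Lemma \ref{rigid} gives $\Phi=\psi$ on it. So $\psi$ extends to an isometric immersion of $W=U\cup B(q,r/30)$. The saturated set $\{z:P(z)\subset W\}$ contains $U$ and $q$. This contradicts the maximality of $U$, and the claim is proved.

\emph{Gluing.} Let $M$ be obtained from $M_1\sqcup M_2$ by identifying $z\in U$ with $\psi(z)$. It is connected and second countable. It is Hausdorff because the graph of $\psi$ is closed. Since $\psi\in\X^2_\loc$ by \eqref{iso}, $M$ carries a solution of class $\X$ in which $M_1$ and $M_2$ are embedded as open sets.

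Let $c$ be an inextendible future-directed causal curve in $M$. A maximal subarc of $c$ in $M_i$ is inextendible in $M_i$, because $M$ is Hausdorff. So $c$ meets $\Sigma$. The futures of $\Sigma$ in $M_1$ and $M_2$ form an open set $M^+$, and the pasts form an open set $M^-$. These sets are disjoint, and their union is $M\setminus\Sigma$. At each point where it meets $\Sigma$, the curve $c$ passes from $M^-$ to $M^+$. Hence it meets $\Sigma$ only once, and $M$ is globally hyperbolic. This proves (b) and finishes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\small
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BS} P. Bernard and S. Suhr, Lyapounov functions of closed cone fields: from Conley theory to time functions, \emph{Comm. Math. Phys.} 359 (2018), 467--498.
\bibitem{CB} Y. Choquet-Bruhat (Four\`es-Bruhat), Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Acta Math.} 88 (1952), 141--225.
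\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969), 329--335.
\bibitem{Ch} P. T. Chru\'sciel, On maximal globally hyperbolic vacuum space-times, \emph{J. Fixed Point Theory Appl.} 14 (2013), 325--353.
\bibitem{CGP} P. T. Chru\'sciel, G. J. Galloway and D. Pollack, Mathematical general relativity: a sampler, \emph{Bull. Amer. Math. Soc.} 47 (2010), 567--638.
\bibitem{CG} P. T. Chru\'sciel and J. D. E. Grant, On Lorentzian causality with continuous metrics, \emph{Classical Quantum Gravity} 29 (2012), 145001.
\bibitem{Da} R. Danchin, On the uniqueness in critical spaces for compressible Navier--Stokes equations, \emph{NoDEA} 12 (2005), 111--128.
\bibitem{DG} W. Donnelly and S. B. Giddings, Diffeomorphism-invariant observables and their nonlocal algebra, \emph{Phys. Rev. D} 93 (2016), 024030.
\bibitem{HKM} T. J. R. Hughes, T. Kato and J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, \emph{Arch. Ration. Mech. Anal.} 63 (1977), 273--294.
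\bibitem{IMOT} P. Isett, Y. Mao, S.-J. Oh and Z. Tao, Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I, arXiv:2509.04617.
\bibitem{KR} S. Klainerman and I. Rodnianski, Rough solutions of the Einstein-vacuum equations, \emph{Ann. of Math.} 161 (2005), 1143--1193.
\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, The bounded $L^2$ curvature conjecture, \emph{Invent. Math.} 202 (2015), 91--216.
\bibitem{KY} H. Kozono and M. Yamazaki, Semilinear heat equations and the Navier--Stokes equation with distributions in new function spaces as initial data, \emph{Comm. Partial Differential Equations} 19 (1994), 959--1014.
\bibitem{LTY} J. Li, W. Tan and Z. Yin, Local existence and uniqueness for the non-resistive MHD equations in homogeneous Besov spaces, \emph{Adv. Math.} 317 (2017), 786--798.
\bibitem{LR} J. Luk and I. Rodnianski, Local propagation of impulsive gravitational waves, \emph{Comm. Pure Appl. Math.} 68 (2015), 511--624.
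\bibitem{MT} Y. Mao and Z. Tao, Localized initial data for Einstein equations, arXiv:2210.09437.
\bibitem{Mi} E. Minguzzi, Causality theory for closed cone structures with applications, \emph{Rev. Math. Phys.} 31 (2019), 1930001.
\bibitem{OT} S.-J. Oh and D. Tataru, The hyperbolic Yang--Mills equation for connections in an arbitrary topological class, \emph{Comm. Math. Phys.} 365 (2019), 685--739.
\bibitem{P} D. Parlongue, Geometric uniqueness for non-vacuum Einstein equations and applications, arXiv:1109.0644.
\bibitem{Sa} C. S\"amann, Global hyperbolicity for spacetimes with continuous metrics, \emph{Ann. Henri Poincar\'e} 17 (2016), 1429--1455.
\bibitem{Sb} J. Sbierski, On the existence of a maximal Cauchy development for the Einstein equations: a dezornification, \emph{Ann. Henri Poincar\'e} 17 (2016), 301--329.
\bibitem{ST} H. F. Smith and D. Tataru, Sharp local well-posedness results for the nonlinear wave equation, \emph{Ann. of Math.} 162 (2005), 291--366.
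\end{thebibliography}

\end{document}
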